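\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,booktabs,xcolor}
\usepackage{algorithm}
\usepackage[noend]{algpseudocode}
\usepackage{mdframed}
\usepackage[colorlinks,citecolor=blue,linkcolor=red!60!black]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{result}[theorem]{Result}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newmdenv[hidealllines=true,backgroundcolor=gray!15]{shadebox}

\newcommand{\E}{\mathbb{E}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cG}{\mathcal{G}}

\title{Online Edge Coloring: The Second-Order Term}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
How many colors beyond the maximum degree $\Delta$ are needed to edge-color an $n$-vertex graph online? Blikstad, Svensson, Vintan and Wajc [FOCS'25] showed that $O(\Delta^{15/16}\log^{1/16}n)$ extra colors suffice deterministically, and $O(\Delta^{15/16}\log^{1/32}n)$ with randomization. For large $\Delta$, the best known randomized bound is $\tilde O(\Delta^{3/4})$, and the best known lower bound is $\Omega(\sqrt\Delta)$.

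We answer the question in both models up to a single logarithmic factor. We give a \emph{deterministic} algorithm with $O\big(\sqrt{\Delta\log n}\,\log(2+\Delta/\log n)\big)$ extra colors, and a \emph{randomized} algorithm with $O\big(\sqrt\Delta\log\Delta+(\Delta\log n)^{1/3}\big)$ extra colors. Whenever these improve on greedy and $n\ge\Delta^4$, we prove lower bounds of $\Omega(\sqrt{\Delta\log n})$ and $\Omega(\sqrt\Delta+(\Delta\log n)^{1/3})$, respectively. For $\sqrt{\log n}\le\Delta\le\log^2n/(\log\log n)^6$, the randomized optimum is therefore $\Delta+\Theta((\Delta\log n)^{1/3})$.
\end{abstract}

\section{Introduction}

The edges of a simple $n$-vertex graph of maximum degree $\Delta$ arrive one at a time. Each must be given a color on arrival, and edges that share a vertex must get different colors. Offline, $\Delta+1$ colors always suffice \cite{Viz64}, whereas the online greedy algorithm may use $2\Delta-1$. Bar-Noy, Motwani and Naor \cite{BMN92} proved that greedy is optimal among deterministic algorithms for small enough $\Delta=O(\log n)$, and among randomized ones for small enough $\Delta=O(\sqrt{\log n})$. They conjectured that $(1+o(1))\Delta$ colors are attainable with randomization once $\Delta=\omega(\log n)$.

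After work on random arrival orders \cite{AMSZ03,BMM12,BGW21}, vertex arrivals \cite{CPW19,SW21} and weaker ratios \cite{KLSST22}, the conjecture was proved by Blikstad, Svensson, Vintan and Wajc \cite{BSVW24a}. Deterministic algorithms for special cases followed \cite{DGS25,BSVW25a}. Then \cite{BSVW25b} showed that both thresholds of \cite{BMN92} are sharp: $(1+o(1))\Delta$ colors are attainable deterministically for $\Delta=\omega(\log n)$, and with randomization for $\Delta=\omega(\sqrt{\log n})$. That algorithm has since been applied in distributed computing \cite{BMV26}.

These results settle the leading term, but they leave a polynomial gap in the number of \emph{extra} colors, those beyond $\Delta$ (see Table~\ref{tab}). Cohen, Peng and Wajc \cite{CPW19} showed that $\Omega(\sqrt\Delta)$ extra colors are necessary. Even for bipartite graphs under one-sided vertex arrivals, the best upper bound we know of is $O(\Delta^{2/3}\log^{1/3}n)$, from \cite{BSVW24b}, where matching the lower bound is posed as an open problem.

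\subsection{Our Results}

We close the polynomial gap, for general graphs under adversarial edge arrivals.

\begin{shadebox}
\begin{result}[Deterministic; see Theorems~\ref{thm:det} and~\ref{thm:detlb}]\label{res:det}
A deterministic online algorithm can edge-color with
\[\Delta+O\Big(\sqrt{\Delta\log n}\cdot\log\big(2+\tfrac{\Delta}{\log n}\big)\Big)\]
colors. For $n\ge4\Delta$, every such algorithm needs $\Delta+\Omega\big(\min\{\Delta,\sqrt{\Delta\log(n/\Delta)}\}\big)$ colors.
\end{result}
\end{shadebox}

\begin{shadebox}
\begin{result}[Randomized; see Theorems~\ref{thm:rand} and~\ref{thm:randlb}]\label{res:rand}
A randomized online algorithm can, with high probability, edge-color with
\[\Delta+O\Big(\sqrt\Delta\log\Delta+(\Delta\log n)^{1/3}\Big)\]
colors. For $n\ge\Delta^4$, every such algorithm needs $\Delta+\Omega\big(\min\{\Delta,\sqrt\Delta+(\Delta\log n)^{1/3}\}\big)$ colors.
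\end{result}
\end{shadebox}

\begin{table}[ht]
\centering\small
\begin{tabular}{lll}
\toprule
 & Deterministic & Randomized\\
\midrule
Upper bound \cite{BSVW24a} & --- & $O(\Delta^{3/4}\log^{1/2}\Delta+\Delta^{2/3}\log^{1/3}n)$\\
Upper bound \cite{BSVW25b} & $O(\Delta^{15/16}\log^{1/16}n)$ & $O(\Delta^{15/16}\log^{1/32}n)$\\
Upper bound, this paper & $O(\sqrt{\Delta\log n}\,\log(2+\Delta/\log n))$ & $O(\sqrt\Delta\log\Delta+(\Delta\log n)^{1/3})$\\
\midrule
Lower bound \cite{CPW19} & $\Omega(\sqrt\Delta)$ & $\Omega(\sqrt\Delta)$\\
Lower bound, this paper & $\Omega(\sqrt{\Delta\log n})$ & $\Omega(\sqrt\Delta+(\Delta\log n)^{1/3})$\\
\bottomrule
\end{tabular}
\caption{Extra colors, for $\Delta$ above the relevant threshold of \cite{BMN92} and $n\ge\Delta^4$.}\label{tab}
\end{table}

Both upper bounds recover the thresholds of \cite{BSVW25b} and improve on its bounds throughout the range above them. Result~\ref{res:rand} is tight up to a constant factor in the additive term for $\sqrt{\log n}\le\Delta\le\log^2n/(\log\log n)^6$. It also shows that the optimum changes form near $\Delta=\log^2n$. Above this point the bound of \cite{CPW19} is correct up to a factor $O(\log\Delta)$, and below it that bound cannot be attained.

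We do not determine the additive term up to a constant factor in general. A factor $\log(2+\Delta/\log n)$ remains in Result~\ref{res:det}, and a factor $\log\Delta$ remains in the first term of Result~\ref{res:rand}. We suspect that the lower bounds are the truth. As in \cite{BSVW25b}, the deterministic algorithm is obtained by a generic derandomization, and we make no claim about its running time.

\subsection{Technical Overview}

This subsection is informal. Suppose we allow $q$ extra colors. Let $N=\Delta+q$, and let $r_v=N-\deg(v)$ be the remaining capacity of vertex $v$.

Our starting point is the martingale of \cite{BSVW24a,BSVW25b}. Each vertex $v$ and color $c$ have a weight $W_{vc}$. It is zero once $c$ is used at $v$, and until then it is the reciprocal of the probability, along the actual execution, that $c$ has survived. Those papers give an edge $uv$ color $c$ with probability about $W_{uc}W_{vc}/N$. The edge then lowers the \emph{stock} $h_{uc}=N/W_{uc}$ by exactly $W_{vc}$, which has mean $1$ and variance about $N/r_v$. Ideally $h_{uc}$ tracks $r_u$ to within $q$. But if all neighbors have $r_v\approx q$, the stock fluctuates by $\Delta/\sqrt q$, which is too much unless $q\ge\Delta^{2/3}$. To go further we need to change the rule.

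\paragraph{Feedback.} The weights remain martingales whatever probabilities are used, so we are free to steer them.
\begin{shadebox}
On the edge $uv$, vertex $u$ adjusts the probability of each color $c$ by a relative amount $\pm\eta/r_v$, in the direction that moves $h_{uc}$ towards $r_u$. Vertex $v$ does the same with $\pm\eta/r_u$.
\end{shadebox}
The size of an adjustment depends on the \emph{other} endpoint. This has two effects. The restoring drift $\eta/r_v$ is proportional to the variance $N/r_v$, so a deviation $y$ has probability $e^{-\Omega(\eta y/N)}$ whatever the neighbors' degrees. And the adjustments made by all of $u$'s neighbors cost $u$ only $\sum\eta/r_u\le\eta\log(N/q)$ in total. This harmonic sum is the source of our logarithmic factors.

\paragraph{Deterministic algorithm (adaptive adversary).} As in \cite{DGS25,BSVW25a,BSVW25b}, it suffices to beat an adaptive adversary. As in \cite{BSVW25b}, we take a union bound over the neighborhoods it might choose, which costs $O(\log n)$ per edge. That is enough for the adversary to overpower the feedback on a small set of colors. We therefore let each endpoint \emph{veto} the few colors whose stock is lowest. A layered induction, in the style of balanced allocations \cite{ABKU99}, shows that no stock ever runs low.

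\paragraph{Randomized algorithm (oblivious adversary).} Here we extract one matching per color, following \cite{CPW19}. A vertex that is left unmatched too often is \emph{bad}. Treating such vertices separately is an idea from \cite{BSVW25b}. In our setting a vertex is bad with probability $e^{-\Omega(q)}$, and $\Theta(q^2/\Delta)$ given vertices are all bad with probability $e^{-\Omega(q^3/\Delta)}$. So for $q^3/\Delta\gg\log n$ every vertex has so few bad neighbors that it can serve them from a small random reserve of colors. Our lower bound shows that the exponent $q^3/\Delta$ is inherent.

\paragraph{Paper outline.} Section~\ref{sec:prelim} sets up the weights and their concentration. The two algorithms are in Sections~\ref{sec:det} and~\ref{sec:rand}, which can be read independently. The lower bounds are in Appendix~\ref{sec:lb}.

\section{Preliminaries}\label{sec:prelim}

\paragraph{Problem statement.} The algorithm knows $n$ and a bound $\Delta<n$ on the maximum degree. Logarithms are natural, and ``with high probability'' means with probability at least $1-1/n$. A color is \emph{free} at $v$ if no edge at $v$ has it. Greedy uses at most $2\Delta-1$ colors, so in the upper bounds we may assume that $n$ exceeds any fixed constant.

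\paragraph{Online adversaries.} An \emph{oblivious} adversary fixes the edge sequence in advance. An \emph{adaptive} adversary sees all earlier random choices before it picks the next edge.

\begin{fact}[\cite{BBKTW94}]\label{fact:derand}
If a randomized algorithm uses at most $k$ colors with positive probability against every adaptive adversary, then some deterministic algorithm always uses at most $k$ colors.
\end{fact}
Indeed, coloring with $k$ colors is a finite game of perfect information, and the hypothesis says that the adversary has no winning strategy.

\paragraph{Layers.} A \emph{layer} for the degree bound $D$ is an online algorithm that, on inputs of maximum degree at most $D$, properly colors some edges with $K(D)$ colors and passes the others on. It has \emph{waste} $w(D)\in\mathbb N$ if, with probability at least $1-n^{-3}$, the edges passed on form a graph of maximum degree at most $D-K(D)+w(D)$. Layers compose in the standard way (cf.\ \cite{CPW19}).

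\begin{lemma}[Peeling]\label{lem:peel}
Let $D^*\ge1$. Suppose that for each integer $D\in[D^*,\Delta]$ there is a layer with $K(D)\ge D/200$ and waste $w(D)\le K(D)/2$ against adaptive (respectively, oblivious) adversaries. Then against such adversaries one can edge-color, with high probability, using at most
\[\Delta+\min\{\Delta,D^*\}+\textstyle\sum_i w(D_i)\]
colors, where the sum is over a sequence with $D^*\le D_i\le(399/400)^i\Delta$.
\end{lemma}
\begin{proof}
Put $D_0=\Delta$ and $D_{i+1}=D_i-K(D_i)+w(D_i)$, stopping at the first $D_m<D^*$. Chain the layers for $D_0,\dots,D_{m-1}$, with disjoint palettes and independent coins, and finish with greedy. Declare failure as soon as some degree bound is about to be violated. Given the coins of the other layers, each layer faces an adversary of the assumed type. So the failure probability is at most $mn^{-3}\le1/n$. The number of colors is at most $\sum_{i<m}K(D_i)+2D_m=\Delta+D_m+\sum_{i<m}w(D_i)$.
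\end{proof}

\subsection{Martingales}

We use two standard inequalities. By Azuma's inequality, a sum of $m$ martingale differences, each at most $b$ in absolute value, exceeds $y$ with probability at most $e^{-y^2/(2mb^2)}$. By Ville's inequality, a nonnegative supermartingale started at $\Phi_0$ ever reaches $y$ with probability at most $\Phi_0/y$.

Both of our algorithms are built on the following process, which is that of \cite{BSVW24a,BSVW25b} with adjustable multipliers. Fix integers $D\ge q\ge1$ and $K\ge1$, put $N=D+q$, and assume $q^2\ge16N$. The palette is $[K]$, and the input has maximum degree at most $D$.

\begin{definition}[Weighted process]\label{def:process}
Let $r_v=N-\deg(v)\ge q$, where $\deg(v)$ counts the edges processed so far. Each pair $(v,c)$ has a \emph{stock} $h_{vc}$, initially $N$. Its \emph{lead} is $A_{vc}=r_v-h_{vc}$. Its \emph{weight} is $W_{vc}=N/h_{vc}$ if $c$ is free at $v$, and $W_{vc}=0$ otherwise. An edge $uv$ is processed as follows.
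\begin{enumerate}
\item Choose multipliers $x_c\in[0,2]$ as a function of the past, and put $p_c=x_cW_{uc}W_{vc}/N$. We require that $\sum_cp_c\le1$, and that $x_c=0$ whenever $c$ is free at an endpoint $w$ with $A_{wc}>q/4$.
\item Give the edge color $c$ with probability $p_c$, and no color with the remaining probability. Let $\xi_c$ be the indicator that it gets color $c$.
\item Multiply $h_{uc}$ and $h_{vc}$ by $1-p_c$, for every $c$.
\end{enumerate}
\end{definition}

If $c$ is free at $u$ before this step, then $h_{uc}p_c=x_cW_{vc}$. Hence the step performs
\begin{equation}\label{eq:step}
A_{uc}\leftarrow A_{uc}+x_cW_{vc}-1,\qquad W_{uc}\leftarrow W_{uc}\cdot\frac{1-\xi_c}{1-p_c}.
\end{equation}
The $i$-th edge of $u$ sees $r_u=N-i+1$, and we will often use
\begin{equation}\label{eq:harm}
\sum_{i=1}^D\frac1{N-i+1}\le\log\frac Nq.
\end{equation}

\begin{fact}\label{fact:inv}
Let $g=4N/q$. If $c$ is free at $u$ before a step at $u$, then the step changes $A_{uc}$ by an amount in $[-1,g]$, and afterwards $h_{uc}\ge r_u/2$. In particular, $W_{uc}\le2N/r_u$ and $p_c\le1/2$ always.
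\end{fact}
\begin{proof}
Inductively all weights are at most $2N/q$. So $p_c\le8N/q^2\le1/2$ and $x_cW_{vc}\le g\le q/4$. A lead can grow only when it is at most $q/4$, so it stays at most $q/2\le r_u/2$.
\end{proof}

Write $W_{vc}[d]$ for the value of $W_{vc}$ while $v$ has degree $d$, or for its final value if $v$ never reaches degree $d$. Then $W_{vc}[d]\le M(d):=2N/(N-d)$. The next two lemmas hold for every weighted process, against adaptive adversaries. The first combines negative association across colors \cite{DR98} with the Cauchy--Schwarz case of Finner's inequality \cite{Fin92} across vertices.

\begin{lemma}[Products]\label{lem:prod}\leavevmode
\begin{enumerate}
\item[(a)] Fix a vertex set $U$, degrees $d_v\le D$, and reals $\alpha_{vc}>-1/M(d_v)$ that are all nonnegative or all nonpositive. Then
\[\E\prod_{v\in U}\prod_c\big(1+\alpha_{vc}W_{vc}[d_v]\big)^{1/2}\le\prod_{v\in U}\prod_c(1+\alpha_{vc})^{1/2}.\]
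\item[(b)] Fix $u\neq v$. With probability at least $1-2e^{-Kq^2/(4N^2)}$, we have $\sum_cW_{uc}\le3K$ at all times, and $\sum_cW_{uc}W_{vc}\le3K$ as long as $uv$ has not been processed.
\end{enumerate}
\end{lemma}
\begin{proof}
Consider one step. Let the reals $y_c$ be determined by the past, have a common sign, and satisfy $f_c:=1+y_c/(1-p_c)>0$. The numbers $p_c(1-1/f_c)$ have a common sign and are less than $1$. Hence
\begin{equation}\label{eq:one}
\E\prod_c\Big(1+y_c\frac{1-\xi_c}{1-p_c}\Big)=\Big(1-\sum_cp_c\big(1-\tfrac1{f_c}\big)\Big)\prod_cf_c\le\prod_cf_c\Big(1-p_c\big(1-\tfrac1{f_c}\big)\Big)=\prod_c(1+y_c).
\end{equation}

(a) Let $\Phi_v=\prod_c(1+\alpha_{vc}W_{vc})$, frozen once $v$ has degree $d_v$. By \eqref{eq:step} and \eqref{eq:one}, $\Phi_v$ is a positive supermartingale, where $f_c>0$ follows from Fact~\ref{fact:inv}. A step changes at most two of the $\Phi_v$. So by Cauchy--Schwarz, $\prod_v\Phi_v^{1/2}$ is a supermartingale too.

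(b) Let $X_c=W_{uc}W_{vc}$, frozen just before $uv$ is processed, and let $M=4N^2/q^2\ge X_c$. Every other edge changes at most one of the two factors. So $\Phi=\prod_c(1+(e-1)X_c/M)$ is a supermartingale by \eqref{eq:one}. It starts at most at $e^{2K/M}$, and by convexity $\Phi\ge e^{\sum_cX_c/M}$. By Ville's inequality, $\sum_cX_c$ ever exceeds $3K$ with probability at most $e^{-K/M}$. The same argument applies to $X_c=W_{uc}$.
\end{proof}

A \emph{slot} is a triple $s=(i,v,d)$ with $1\le i\le D$, $v$ a vertex, and $0\le d<D$. It describes the $i$-th edge of a vertex $u$, if that edge goes to $v$ at a time when $v$ has degree $d$. At that time $r_u$ and $r_v$ equal $r:=N-i+1$ and $r':=N-d$. Given a sign $\sigma\in\{\pm1\}$ and \emph{gains} $a,a'\in(0,q/2]$, define
\begin{equation}\label{eq:slot}
\kappa_s=1-\frac{\sigma a}{r'}+\frac{\sigma a'}{r},\qquad
z_{sc}=\sigma\big(\kappa_sW_{vc}[d]-1\big)-\frac{2a'}r,\qquad
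\gamma_s=\frac{a+a'r'/r}{16N}.
\end{equation}
Here $\kappa_s\in[\frac12,\frac32]$ is the multiplier that results when $u$ pushes with gain $a$ and $v$ pushes the opposite way with gain $a'$. By \eqref{eq:step}, $z_{sc}$ is the resulting change in $\sigma A_{uc}$, minus an allowance of $2a'/r$.

\begin{lemma}[Star Lemma]\label{lem:star}
Fix $\sigma,a,a'$ and a set of slots with distinct vertices. For each of these slots $s$, fix $S_s\subseteq[K]$ and $\lambda_s\in[0,\gamma_s]$. Then for all $y$,
\[\Pr\Big[\sum_s\lambda_s\sum_{c\in S_s}z_{sc}\ge y\Big]\le e^{-y}.\]
\end{lemma}
\begin{proof}
For a slot $s$ and $c\in S_s$, write $W=W_{vc}[d]$, $M=2N/r'$, $\eps=(a/r'+a'/r)/2\le1/2$ and $\theta=\lambda_s\kappa_s$. Expanding gives
\[z_{sc}=\kappa_s\big(\sigma(W-1)-\eps\big)-(2-\kappa_s)\eps,\qquad\text{so}\qquad\lambda_sz_{sc}\le\sigma\theta W-\theta(\sigma+\eps).\]
Also $\theta\le2\gamma_s=\eps/(2M)$. Put $\alpha_{vc}=(e^{2\sigma\theta M}-1)/M$. By convexity, $e^{2\sigma\theta W}\le1+\alpha_{vc}W$. Since $e^t\le1+t+t^2$ for $|t|\le1$, we have $\alpha_{vc}\le2\sigma\theta+4\theta^2M\le2\theta(\sigma+\eps)$. Take $\alpha_{vc}=0$ for $c\notin S_s$. Lemma~\ref{lem:prod}(a) now gives $\E\exp(\sum_s\sum_{c\in S_s}\lambda_sz_{sc})\le1$, and Markov's inequality finishes the proof.
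\end{proof}

\section{Deterministic (via Adaptive) Online Edge Coloring}\label{sec:det}

\begin{theorem}\label{thm:det}
There is a deterministic online algorithm that, given $n$ and $\Delta$, edge-colors with $\Delta+O\big(\sqrt{\Delta\log n}\,\log(2+\Delta/\log n)\big)$ colors.
\end{theorem}

By Fact~\ref{fact:derand} and Lemma~\ref{lem:peel}, our task is to build one layer that withstands an adaptive adversary.

\subsection{The Algorithm}

\begin{definition}[Parameters]
Let $L=\log n$, and let $C_0L\le D<n$ for a large absolute constant $C_0$. Put
\[J=\log(D/L),\qquad\eta=50\sqrt{DL},\qquad q=\lceil16\eta J\rceil,\qquad K=\lfloor D/12\rfloor,\qquad N=D+q.\]
\end{definition}
For large $C_0$ we have $6q\le K$, $N\le2D$, $q^2\ge16N$ and $1\le\log(N/q)\le J\le L$.

\begin{algorithm}[ht]
\caption{A layer against adaptive adversaries}\label{alg:det}
\begin{algorithmic}[1]
\Statex Run the weighted process. When $e=uv$ arrives, choose the multipliers as follows.
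\State Let $F_e$ be the set of colors free at both $u$ and $v$. The \emph{mass} of $c\in F_e$ is $\mu_c=W_{uc}W_{vc}/N$.
\State $\tau\gets\eta/(r_u+r_v)$.
\For{$w\in\{u,v\}$}
\State For $c\in F_e$, let $s_{wc}=+1$ if $A_{wc}\le0$, and $s_{wc}=-1$ otherwise. \Comment{feedback}
\State Sort $F_e$ by decreasing $A_{wc}$. Vertex $w$ \emph{vetoes} the shortest prefix of mass at least $\tau$, or all of $F_e$ if there is no such prefix.
\EndFor
\State $x_c\gets1+s_{uc}\,\eta/r_v+s_{vc}\,\eta/r_u$ for each $c\in F_e$ not vetoed; $x_c\gets0$ for all other $c$.
\State Set $x_c\gets0$ for each $c$ with $\max\{A_{uc},A_{vc}\}>q/4$. \label{line:cap}
\State If $\sum_cx_c\mu_c>1$, set all $x_c\gets0$. \label{line:sum}
\end{algorithmic}
\end{algorithm}

Lines~\ref{line:cap} and~\ref{line:sum} make Algorithm~\ref{alg:det} a weighted process in every execution. We will see that with high probability they change nothing. Edges that get no color are passed on.

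\begin{fact}\label{fact:veto}
The colors vetoed by $u$ have total mass at most $2\tau$. If $u$ does not veto all of $F_e$, then the colors it vetoes satisfy $\sum_cW_{vc}\ge\tau r_u/2$.
\end{fact}
\begin{proof}
By Fact~\ref{fact:inv}, a single color has mass at most $4N/(r_ur_v)\le8N/(q(r_u+r_v))\le\tau$. For the second claim, the vetoed mass is at least $\tau$, and $\mu_c\le2W_{vc}/r_u$.
\end{proof}

\subsection{Analysis}

\paragraph{Analysis overview.} We first show that every neighborhood the adversary can assemble passes a family of tests. From these tests we deduce that no lead becomes large. We then show that few free colors have a very negative lead. So every vertex uses up its palette almost on schedule.

For a vertex $u$, let $e_i=uv_i$ be its $i$-th edge. Let $r(i)$, $r'(i)$ and $w_{ic}$ be the values of $r_u$, $r_{v_i}$ and $W_{v_ic}$ when $e_i$ arrives. Write $\kappa_i^\sigma$, $z^\sigma_{ic}$ and $\gamma_i$ for the quantities \eqref{eq:slot} of the slot of $e_i$, with gains $a=a'=\eta$. Put
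\[b_i=\frac{\eta\,r(i)}{8(r(i)+r'(i))},\qquad H=\frac{128D\log D}{\eta}.\]
The quantity $b_i$ is the bias that the adversary can buy by selecting $v_i$. Directly from the definitions,
\begin{equation}\label{eq:b}
\gamma_ib_i=\frac{\eta^2}{128N}\ge9L,\qquad\gamma_i\ge\frac\eta{32D},\qquad\frac\eta{32D}\le b_i\le\frac\eta8,\qquad H\le\frac\eta{19}.
\end{equation}
A \emph{test} is a set $\cT$ of pairs $(c,I)$, where $c$ is a color and $I\subseteq[D]$ is an interval, such that the intervals paired with any one color are disjoint.

\begin{lemma}[Test Lemma]\label{lem:test}
With probability at least $1-n^{-5}$, for every vertex $u$, sign $\sigma$, test $\cT$ and set $T$ of indices of edges of $u$,
\[\sum_{i\in T}Z_i\le\sum_{i\in T}b_i+|\cT|H,\qquad\text{where } Z_i=\sum_{(c,I)\in\cT:\ i\in I}z^\sigma_{ic}.\]
\end{lemma}
\begin{proof}
Fix $\sigma$, a test of size $k\ge1$, and $m\ge1$ slots with distinct vertices. Define $Z_s$ for these slots as in the statement. By the Star Lemma,
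\[\Pr\Big[\sum_s\gamma_sZ_s\ge9Lm+4k\log D\Big]\le n^{-9m}D^{-4k}.\]
There are at most $n^{3m}$ choices of slots and $D^{3k}$ choices of tests. So with probability at least $1-n^{-5}$, none of these events occurs for any $\sigma$, $k$ and $m$.

Now take $u,\sigma,\cT,T$ as in the statement, and let $T'=\{i\in T:Z_i>b_i\}$. The graph is simple, so the slots of the edges in $T'$ have distinct vertices. Since $\gamma_ib_i\ge9L$, we get $\sum_{i\in T'}\gamma_i(Z_i-b_i)\le4|\cT|\log D$. Finally, use $\gamma_i\ge\eta/(32D)$.
\end{proof}

Call an execution \emph{good} if the conclusion of the Test Lemma holds, and the conclusion of Lemma~\ref{lem:prod}(b) holds for all pairs of vertices. Since $Kq^2/(4N^2)\ge10L$, an execution is good with probability at least $1-2n^{-5}$. In a good execution, $\sum_cx_c\mu_c\le6K/N\le1$, so line~\ref{line:sum} has no effect. The next lemma shows the same for line~\ref{line:cap}.

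\begin{lemma}[Lead Lemma]\label{lem:lead}
In a good execution, $A_{uc}\le q/4$ whenever $c$ is free at $u$.
\end{lemma}

\begin{lemma}[Lag Lemma]\label{lem:lag}
With probability at least $1-n^{-3}$, every vertex $u$ ends with at most $r_u+2q$ free colors.
\end{lemma}

We prove these two lemmas in the next two subsections.

\begin{proof}[Proof of Theorem~\ref{thm:det}]
Suppose $u$ ends with degree $d$ and at most $N-d+2q$ free colors. Then the number of its edges passed on is at most $d-K+(N-d+2q)=D-K+3q$. So by the Lag Lemma, Algorithm~\ref{alg:det} is a layer with waste $3q=O(\sqrt{DL}\log(D/L))$. Apply Lemma~\ref{lem:peel} with $D^*=C_0L$. The wastes are dominated by a geometric series with sum $O(\sqrt{\Delta L}\log(2+\Delta/L))$, and $\min\{\Delta,C_0L\}=O(\sqrt{\Delta L})$. Fact~\ref{fact:derand} makes the algorithm deterministic.
\end{proof}

\subsection{No Color Runs Ahead: Proof of Lemma~\ref{lem:lead}}

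Fix $u$. For a color $c$ that is free at $u$ before $e_i$, let $A_c(i)$ be its lead after $e_i$, with $A_c(0)=0$. Put
\[B_c(i)=A_c(i)-\sum_{j\le i}\frac{2\eta}{r(j)}.\]
By \eqref{eq:harm}, $B_c(i)\le A_c(i)\le B_c(i)+2\eta J$. Each step changes $B_c$ by an amount in $[-2,g]$.

Let $V_i$ be the set of colors that $u$ vetoes on $e_i$. If $B_c(i-1)>0$, then the lead is positive. So $x_c\le\kappa_i^+$, and $x_c=0$ if $c\in V_i$. By \eqref{eq:step} and $\kappa_i^+\ge1/2$,
\begin{equation}\label{eq:up}
B_c(i)-B_c(i-1)\le z^+_{ic}-\tfrac12w_{ic}\one[c\in V_i]\qquad\text{whenever }B_c(i-1)>0.
\end{equation}

Let $\omega=H+g+2$. For $j\ge0$, let $T_j$ be the set of indices $i$ for which some $c\in F_{e_i}\setminus V_i$ has $B_c(i-1)>j\omega$. Then $T_{j+1}\subseteq T_j$. If $i\notin T_j$, then every color above level $j\omega$ has $x_cw_{ic}=0$, so its $B_c$ decreases. We claim that
\begin{equation}\label{eq:halve}
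\sum_{i\in T_{j+1}}b_i\le\frac12\sum_{i\in T_j}b_i.
\end{equation}

To prove this we build a test $\cT$. For each color $c$, consider the maximal intervals of indices $i$ such that $c$ is free at $u$ before $e_i$ and $B_c(i-1)>j\omega$. Cut each interval off after its last index $i$ with $B_c(i-1)>(j+1)\omega$, and discard it if it has no such index. Put the resulting pairs $(c,[i_1,i_2])$ in $\cT$. By maximality, $B_c(i_1-1)\le j\omega+g$. By the choice of $i_2$, $B_c(i_2)\ge(j+1)\omega-2$. So $B_c$ gains at least $H$ over each interval.

Add up these gains. Drop the steps $i\notin T_j$, which contribute negatively, and apply \eqref{eq:up} to the other steps.

Consider an index $i\in T_{j+1}$. Some color above level $(j+1)\omega$ escaped $u$'s veto, and $u$ vetoes in order of decreasing lead. So every $c\in V_i$ is above level $(j+1)\omega$, and hence $i$ lies in one of the intervals of $c$. Moreover, $\sum_{c\in V_i}w_{ic}\ge4b_i$ by Fact~\ref{fact:veto}. Together with the Test Lemma, this gives
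\[|\cT|H\le\sum_{i\in T_j}Z_i-2\sum_{i\in T_{j+1}}b_i\le\sum_{i\in T_j}b_i+|\cT|H-2\sum_{i\in T_{j+1}}b_i,\]
which is \eqref{eq:halve}.

By \eqref{eq:b} and \eqref{eq:halve}, $T_j$ is empty once $2^j>4D^2$, in particular for $j=\lfloor4\log D\rfloor$. A color above this level can only descend, so $B_c\le4\omega\log D+g$ throughout. For large $C_0$ we have $\omega\le3\sqrt{D/L}\log D$. Also $\log^2D\le2J^2+2\log^2L\le4LJ$. Therefore
\[B_c\le13\sqrt{D/L}\,\log^2D\le52\sqrt{DL}\,J\le2\eta J,\]
and $A_c\le4\eta J\le q/4$. \qed

\subsection{Few Colors Fall Behind: Proof of Lemma~\ref{lem:lag}}

Fix $u$, and keep the notation $A_c(i)$. Group the indices $i$ into \emph{phases} $P=\{i:R/2<r(i)\le R\}$, for $R=N,N/2,N/4,\dots$. There are at most $3J$ nonempty phases. Define
\[\phi_{Pc}(i)=\max\Big\{0,\ \max_{I}\sum_{j\in I}z^-_{jc}-H\Big\},\qquad
\ell_c(i)=\sum_P\phi_{Pc}(i)+\sum_{j\le i}2w_{jc}\one[c\text{ is vetoed on }e_j].\]
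Here $I$ ranges over the intervals in $P\cap[i]$, and vetoes by either endpoint count. The \emph{delay} $\ell_c(i)$ is nondecreasing in $i$, and it is determined before the color of $e_i$ is drawn.

\paragraph{The delay bounds the stock.} Consider a good execution, and a color $c$ that is free at $u$ with $A_c(j-1)\le0$. Lines~\ref{line:cap} and~\ref{line:sum} have no effect. So if $w_{jc}>0$ and $c$ is not vetoed, then $x_c\ge\kappa^-_j$. Hence
\[A_c(j-1)-A_c(j)\le z^-_{jc}+\frac{2\eta}{r(j)}+2w_{jc}\one[c\text{ is vetoed on }e_j].\]
A step that starts from a positive lead ends with lead at least $-1$. Sum the displayed inequality over the steps after the last such step (over all steps, if there is none), and split the sum by phases. This gives $-A_c(i)\le1+2\eta J+3JH+\ell_c(i)\le q+\ell_c(i)$. Thus every color free at $u$ satisfies
\begin{equation}\label{eq:stock}
h_{uc}\le2r_u+\ell_c.
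\end{equation}

\paragraph{Few free colors have a large delay.} Let $Y(i)=\sum_c\min\{1,\ell_c(i)/h_{uc}\}$, evaluated after $e_i$, where the sum is over the colors then free at $u$. Let $h_c$ be the stock before $e_i$. For $c$ free before $e_i$, put $y_c=\min\{1,\ell_c(i)/h_c\}$. Then $Y(i)\le\sum_cy_c(1-\xi_c)/(1-p_c)$, and so
\begin{equation}\label{eq:Y}
Y(i)-Y(i-1)\le\sum_{c\text{ free}}\frac{\ell_c(i)-\ell_c(i-1)}{h_c}+\zeta_i,\qquad\text{where }\zeta_i=\sum_{c\text{ free}}y_c\frac{p_c-\xi_c}{1-p_c}.
\end{equation}
In every execution the $\zeta_i$ are martingale differences with $|\zeta_i|\le2$. By Azuma's inequality, $\sum_i\zeta_i\le\eta$ except with probability $e^{-\eta^2/(8D)}\le n^{-10}$.

We now sum the other term of \eqref{eq:Y} over $i$, in a good execution.
\begin{itemize}
\item \emph{Vetoes.} We have $w_{ic}/h_c=\mu_c$. So by Fact~\ref{fact:veto}, the vetoes on $e_i$ contribute at most $8\tau\le8\eta/r(i)$. Their total is at most $8\eta J$.
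\item \emph{Phases.} Fix a phase $P$ with parameter $R$. Form a test by pairing each color whose final $\phi_{Pc}$ is positive with its maximizing interval. The Test Lemma gives $\sum_c\phi_{Pc}\le\sum_{i\in P}b_i\le R\eta/8$. The terms $\phi_{Pc}$ grow only during $P$, when $h_c>R/4$. So each phase contributes at most $\eta/2$, and the total is at most $2\eta J$.
\end{itemize}
Hence the final value of $Y$ is at most $11\eta J\le q$.

\paragraph{Counting.} Consider the colors free at $u$ at the end. By \eqref{eq:stock}, one with $\ell_c>2r_u$ contributes at least $1/2$ to $Y$, so there are at most $2q$ of these. One with $\ell_c\le2r_u$ has $W_{uc}\ge N/(4r_u)$. Since $\sum_cW_{uc}\le3K$, there are at most $12Kr_u/N\le r_u$ of those. The total failure probability over all $u$ is at most $2n^{-5}+n^{-9}\le n^{-3}$. \qed

\section{Randomized (Oblivious) Online Edge Coloring}\label{sec:rand}

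\begin{theorem}\label{thm:rand}
There is a randomized online algorithm that, given $n$ and $\Delta$, edge-colors any obliviously generated input with $\Delta+O\big(\sqrt\Delta\log\Delta+(\Delta\log n)^{1/3}\big)$ colors, with high probability.
\end{theorem}

\paragraph{Changes from Section~\ref{sec:det}.} The neighborhoods are now fixed in advance, so vetoes are unnecessary and colors can be handled one at a time. On the other hand, $q$ may be far below $\log n$. Some vertices will then be unlucky, and we need strong bounds on the probability that several are unlucky together. The following lemma supplies them. Its proof is in Section~\ref{sec:match}.

\begin{lemma}[Matching Lemma]\label{lem:match}
There is a constant $C$ with the following property. Let $D\ge2$ and $q$ be integers with $C\sqrt D\log D\le q\le D/C$, and put $N=D+q$. There is an online matching algorithm for obliviously generated graphs of maximum degree at most $D$ such that the following holds. If $U$ is a set of at most $q^2/(2000N)$ vertices, each of degree at least $D-q$, then the number $X$ of unmatched vertices in $U$ satisfies
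\[\E\,e^X\le e^{13q|U|/N}.\]
\end{lemma}

\subsection{The Algorithm}

\begin{definition}[Parameters for the oblivious case]
Let $C_1$ be large in terms of $C$, and let $C_2$ be large in terms of $C_1$. For $D\ge C_2\sqrt{\log n}$, put
\[q=\Big\lceil C_1\big(\sqrt D\log D+(D\log n)^{1/3}\big)\Big\rceil,\qquad K=\Big\lfloor\frac D{100}\Big\rfloor,\qquad\beta=\Big\lfloor\frac{q^2}{10^4D}\Big\rfloor,\]
and $D_c=D+q-c+1$ for $1\le c\le K+1$.
\end{definition}
These choices give $6q\le K$, $1\le\beta\le q$ and $0.99D\le D_c\le2D$. The Matching Lemma applies with parameters $(D_c,q)$ to sets of at most $\beta$ vertices.

Algorithm~\ref{alg:rand} maintains graphs $G_1\supseteq\dots\supseteq G_{K+1}$, where $G_1$ is the input and $G_c$ has maximum degree at most $D_c$. It first computes a \emph{tentative} coloring, and then overrides it at bad vertices. The overrides have no effect on the tentative coloring of later edges.

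\begin{algorithm}[ht]
\caption{A layer against oblivious adversaries}\label{alg:rand}
\begin{algorithmic}[1]
\Statex \textbf{Initialization:} Each vertex $v$ puts each color of $[K]$ in its \emph{reserve} $R_v$ independently with probability $q/D$. For each $c\in[K]$, start an independent copy $\mathcal M_c$ of the matching algorithm with parameters $(D_c,q)$.
\Statex \textbf{When $e=uv$ arrives:}
\For{$c=1,\dots,K$}
\State Present $e$ to $\mathcal M_c$.
\If{$\mathcal M_c$ matches $e$ and $c\notin R_u\cup R_v$} give $e$ tentative color $c$ and exit the loop.
\EndIf
\If{$u$ or $v$ has degree $D_{c+1}$ in $G_{c+1}$} declare each such endpoint \emph{bad} forever and exit the loop.
\EndIf
\State Add $e$ to $G_{c+1}$.
\EndFor
\If{neither endpoint is bad} give $e$ its tentative color, if it has one.
\ElsIf{only one endpoint, say $u$, is bad} give $e$ a color of $R_v$ that is free at $u$ and $v$, if there is one.
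\EndIf
\State If $e$ has no color, pass it on.
\end{algorithmic}
\end{algorithm}

The coloring is proper. Reserve colors are checked explicitly. Suppose a tentative color $c$ is used at $u$, which is then not bad. Each earlier color at $u$ is either another tentative color, which differs from $c$ because $\mathcal M_c$ outputs a matching, or a color of $R_u$, which does not contain $c$.

\subsection{Analysis}

\begin{lemma}[Few Bad Neighbors]\label{lem:bad}
With probability at least $1-n^{-4}$, every vertex has fewer than $\beta$ neighbors that ever become bad.
\end{lemma}
\begin{proof}
Let $y_c(u)=D_c-\deg_{G_c}(u)$, where degrees are taken at the end of the input. Let $\chi_c(u)$ be the indicator that no edge at $u$ gets tentative color $c$. Then $y_1(u)\ge q$ and $y_{c+1}(u)\ge y_c(u)-\chi_c(u)$.

If $u$ is declared bad in iteration $c$, then $\deg_{G_c}(u)-1+\chi_c(u)>D_{c+1}$, which forces $y_c(u)=0$. The sequence $y_1(u),y_2(u),\dots$ descends by at most one at a time. So a bad vertex has at least $q$ colors $c$ with $y_c(u)\le q$ and $\chi_c(u)=1$.

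Fix a set $U$ of $\beta$ vertices. Put $U_c=\{u\in U:y_c(u)\le q\}$ and $X_c=\sum_{u\in U_c}\chi_c(u)$. Condition on the matching coins and the reserve coins of all colors below $c$. This fixes $G_c$, its arrival order and $U_c$.

A vertex counted by $X_c$ is either unmatched by $\mathcal M_c$, or matched by an edge that has $c$ in the reserve of an endpoint. Given the matching, the latter happens to its edges independently, each with probability at most $2q/D$. Each such edge adds at most $2$ to $X_c$. By the Matching Lemma, the conditional expectation of $e^{X_c}$ is therefore at most
\[e^{13q\beta/(0.99D)}\big(1+2(e^2-1)q/D\big)^\beta\le e^{27q\beta/D}.\]
Hence $\E\exp(\sum_cX_c)\le e^{0.27q\beta}$. If all of $U$ is bad, then $\sum_cX_c\ge q\beta$, which has probability at most $e^{-q\beta/2}$.

There are at most $nD^\beta$ sets $U$ that lie in the neighborhood of a vertex. Since $q\ge4\log D$ and $q\beta\ge q^3/(2\cdot10^4D)\ge20\log n$, the union bound gives $ne^{-q\beta/4}\le n^{-4}$.
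\end{proof}

\begin{lemma}[Reserves]\label{lem:res}
With probability at least $1-n^{-4}$, for every vertex $u$ and every set $S$ of $q$ colors, fewer than $q$ neighbors $v$ of $u$ have $|R_v\cap S|<\beta$.
\end{lemma}
\begin{proof}
The variables $|R_v\cap S|$ are independent binomials with mean $q^2/D\ge2\beta$. By the Chernoff bound, each is below $\beta$ with probability at most $e^{-q^2/(8D)}$. A union bound over $u$, $S$ and $q$ neighbors gives $nD^{2q}e^{-q^3/(8D)}\le n^{-4}$, for large $C_1$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:rand}]
Assume the conclusions of Lemmas~\ref{lem:bad} and~\ref{lem:res}, and fix a vertex $u$. If $u$ ends with fewer than $q$ free colors, then at most $D-K+q$ of its edges are passed on. Otherwise, let $S$ be a set of $q$ colors that are free at $u$ at the end. An edge $uv$ that is passed on is of one of three types, according to the status of its endpoints when it is passed on.
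\begin{enumerate}
\item Neither endpoint is bad. Then $uv\in G_{K+1}$, so there are at most $D-K+q$ such edges.
\item The vertex $v$ is bad. There are fewer than $\beta\le q$ such edges.
\item Only $u$ is bad. Then all of $R_v\cap S$ was already used at $v$. As $v$ is not bad, it has used colors of $R_v$ only on edges to bad neighbors. So $|R_v\cap S|<\beta$, and there are fewer than $q$ such edges.
\end{enumerate}
Thus Algorithm~\ref{alg:rand} is a layer with waste $3q$. Apply Lemma~\ref{lem:peel} with $D^*=C_2\sqrt{\log n}$. The wastes are dominated by a geometric series with sum $O(\sqrt\Delta\log\Delta+(\Delta\log n)^{1/3})$. Also $\min\{\Delta,D^*\}\le\Delta^{1/3}(D^*)^{2/3}=O((\Delta\log n)^{1/3})$.
\end{proof}

\subsection{One Color at a Time: Proof of Lemma~\ref{lem:match}}\label{sec:match}

Run the weighted process with $K=1$, and drop the color index. Put
\[J=\log(N/q),\qquad m=q^2/N,\qquad a=q/(40J).\]
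For large $C$, we have $J\ge1$ and $g\le q/40$. Moreover $m/J\ge\frac12C^2\log D$, and $qJ^2/N$ is as small as we like. On the edge $uv$, set $x=0$ if an endpoint has lead above $q/4$. Otherwise set
\[x=1+\frac{s_u}{r_v}+\frac{s_v}{r_u},\qquad\text{where }s_w=\begin{cases}a&\text{if }A_w\le0,\\-a&\text{if }0<A_w\le q/8,\\-q/2&\text{if }A_w>q/8.\end{cases}\]
Then $x\in[0,2]$, and $p\le1/2$ by Fact~\ref{fact:inv}. The third case is an emergency brake. Without it we would lose a factor $J^{1/3}$ in the second term of Theorem~\ref{thm:rand}.

The input is fixed, so the slots of each vertex are fixed. Let $\mathcal E_u(\sigma,a_1,a_2,y)$ be the event that $\sum_{i\in I}z_i\le y$ for every interval $I$ of edges of $u$, where $z_i$ is given by \eqref{eq:slot} with sign $\sigma$ and gains $a_1,a_2$. By the Star Lemma with $\lambda_s=a_1/(16N)$, this event fails with probability at most $D^2e^{-a_1y/(16N)}$.

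Suppose it holds. Consider an interval of steps at $u$ in which $u$ is unmatched and $\sigma x\le\sigma\kappa_i$ whenever the neighbor is unmatched. By \eqref{eq:step} and \eqref{eq:harm}, $\sigma A_u$ grows by at most $y+2a_2J$ over this interval. We use this in four ways. Each time, we take the interval of steps since the lead last crossed the relevant threshold. All statements concern vertices while they are unmatched.
\begin{enumerate}
\item[(i)] $\mathcal E_u(+,a,a,q/20)$ covers the steps with $A_u>0$. It gives $A_u\le g+q/10\le q/8$.
\item[(ii)] $\mathcal E_u(-,a,a,q/20)$ covers the steps with $A_u\le0$, provided no neighbor's lead exceeds $q/8$. It gives $-A_u\le1+q/10\le q$.
\item[(iii)] $\mathcal E_u(+,q/2,a,q/20)$ covers the steps with $A_u>q/8$. It gives $A_u\le q/8+g+q/10\le q/4$.
\item[(iv)] $\mathcal E_u(-,a,q/2,qJ)$ covers the steps with $A_u\le0$, provided no neighbor's lead exceeds $q/4$. It gives $-A_u\le1+2qJ\le3qJ$.
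\end{enumerate}

We may assume $U\ne\emptyset$. The vertices in or adjacent to $U$ number at most $2D^2$. Let $\cG_1$ be the event that the events in (i) and (ii) hold at all of them, and define $\cG_2$ likewise from (iii) and (iv). Then
\[\Pr[\neg\cG_1]\le4D^4e^{-m/(12800J)}\le e^{-m/(20000J)},\qquad\Pr[\neg\cG_2]\le4D^4e^{-m/640}\le e^{-m/1000}.\]
Every $u\in U$ ends with $r_u\le2q$. So an unmatched $u\in U$ ends with $h_u\le3q$ on $\cG_1$, and with $h_u\le5qJ$ on $\cG_2$.

An unmatched vertex with $h_u\le h$ has $W_uh/N\ge1$. So if all unmatched vertices of $U$ end with stock at most $h$, then for $\theta>0$,
\[e^{\theta X}\le\prod_{u\in U}\big(1+(e^{2\theta}-1)W_u[D]\,h/N\big)^{1/2}.\]
Lemma~\ref{lem:prod}(a) now yields
\[\E\big[e^X\one_{\cG_1}\big]\le e^{11q|U|/N},\qquad\E\big[e^{2X}\one_{\cG_2}\big]\le e^{135qJ|U|/N}.\]
Recall that $X\le|U|\le m/2000$. Using Cauchy--Schwarz on the event $\cG_2\setminus\cG_1$,
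\[\E\,e^X\le e^{11q|U|/N}+\exp\Big(-\frac m{40000J}+\frac{68qJ}N\cdot\frac m{2000}\Big)+e^{m/2000-m/1000}.\]
Since $qJ^2/N$ is small and $m/J\ge\frac12C^2\log D$, each of the last two terms is at most $1/N$. Hence $\E\,e^X\le e^{11q|U|/N}(1+2/N)\le e^{13q|U|/N}$. \qed

\appendix
\section{Lower Bounds}\label{sec:lb}

In both proofs we refute an algorithm that has $k=\Delta+t-1$ colors. By renaming colors in order of first use, we may take its palette to be $[k]$. A vertex of degree $\Delta-1$ then has exactly $t$ free colors.

\subsection{Deterministic Algorithms}

The following is a quantitative form of the pigeonhole argument of \cite{BMN92}.

\begin{theorem}\label{thm:detlb}
Let $n\ge4\Delta$, and let $t$ be a positive integer with $t\le\min\big\{\Delta/2,\sqrt{(\Delta/2)\log(n/(2\Delta))}\big\}$. Every deterministic online algorithm can be forced to use at least $\Delta+t$ colors.
\end{theorem}
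\begin{proof}
Set one vertex aside, and present as many disjoint copies of $K_\Delta$ as fit on the rest. This gives at least $n/2$ vertices of degree $\Delta-1$. A uniformly random set $S$ of $t$ colors misses the free colors of any one of them with probability
\[\prod_{i<t}\Big(1-\frac t{k-i}\Big)\ge\Big(1-\frac t\Delta\Big)^t\ge e^{-2t^2/\Delta}\ge\frac{2\Delta}n.\]
So for some $S$, there are $\Delta$ vertices with no free color in $S$. Join the last vertex to all of them. Its $\Delta$ edges need distinct colors outside $S$, but there are only $\Delta-1$ such colors.
\end{proof}

\subsection{Randomized Algorithms}

The term $\sqrt\Delta$ below is due to \cite{CPW19}. Our gadget yields it along with the new term.

\begin{theorem}\label{thm:randlb}
There is a constant $c>0$ with the following property. Let $n\ge\Delta^4$, and let $t$ be a positive integer with $t\le c\min\{\Delta,\sqrt\Delta+(\Delta\log n)^{1/3}\}$. For every randomized online algorithm there is a fixed input on which it uses at least $\Delta+t$ colors with probability at least $1-1/e$.
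\end{theorem}
\begin{proof}
Take $c\le1/16$, and let $j=16t\le\Delta$. Put $R=1$ if $t^2\le\Delta/64$, and $R=\lceil(3/2)^{8t^2/\Delta}\rceil$ otherwise.

\paragraph{The gadget.} It opens with disjoint stars. There are $\Delta$ stars with $\Delta-j$ leaves, whose centers form a set $X$. There are $jR$ stars with $\Delta-1$ leaves, whose centers form a set $Y$. Then comes one of the following \emph{endings}:
\begin{itemize}
\item join $j$ new vertices to all of $X$; or
\item for some $u\in X$ and some $j$-element set $Y'\subseteq Y$, join $u$ to all of $Y'$.
\end{itemize}
The gadget has at most $3\Delta^2R$ vertices, and there are $E=1+\Delta\binom{jR}j$ endings. We claim that for every proper coloring of the stars from $[k]$, some ending cannot be colored.

Call a color \emph{light} if it is free at no more than $2t|Y|/k$ vertices of $Y$. At least $k/2$ colors are light. Suppose the first ending can be colored. Each new vertex then sees all but $t-1$ colors, and so at least $k/2-t\ge\Delta/4$ light ones. By averaging, some $u\in X$ has a set $T$ of $j/4=4t$ light free colors. Writing $F_v$ for the set of colors free at $v$, we have
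\[\sum_{v\in Y}|F_v\cap T|\le\frac{8t^2}\Delta|Y|.\]
We now find a $t$-element set $S\subseteq T$ that misses $F_v$ for $j$ vertices $v\in Y$.
\begin{itemize}
\item If $R=1$, the sum is at most $128t^3/\Delta\le2t$. So at least $t$ colors of $T$ lie in no $F_v$.
\item Otherwise choose $S$ uniformly at random. It misses a given set of $s\le t$ colors of $T$ with probability $\prod_{i<s}(1-\frac t{4t-i})\ge(2/3)^s$. By Jensen's inequality, it misses $F_v$ for at least $|Y|(2/3)^{8t^2/\Delta}\ge j$ vertices $v$ in expectation.
\end{itemize}
Let $Y'$ consist of $j$ such vertices. The ending $(u,Y')$ needs $j$ colors from $F_u\setminus S$. But $|F_u|=j+t-1$, so only $j-1$ are available. This proves the claim.

\paragraph{Repetition.} Present $E$ disjoint gadgets in turn, each with an independent, uniformly random ending. Whatever happened before, the algorithm fails on the current gadget with probability at least $1/E$. So it survives all of them with probability at most $1/e$, and by averaging the same holds for some fixed choice of endings.

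It remains to check that $3\Delta^2RE\le n$. If $R=1$, then $E=\Delta+1$, and $n\ge\Delta^4$ suffices. Otherwise $t>\sqrt\Delta/8\ge2c\sqrt\Delta$, so the hypothesis gives $t\le2c(\Delta\log n)^{1/3}$. In this case $\log(eR)=O(t^2/\Delta)$ and $E\le2\Delta(eR)^j$. Hence
\[\log(3\Delta^2RE)=O(\log\Delta+t^3/\Delta)=O(t^3/\Delta),\]
which is at most $\log n$ for small enough $c$.
\end{proof}

\end{document}
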